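\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\muR}{\mu_{\RR}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Real morsifications in three variables]{Real morsifications in three variables:\\ a linear loss of real critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

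\begin{abstract}
We study how many of the $\mu$ critical points of a real isolated singularity can be made real by a small real perturbation. In two variables all of them can. We construct singularities in three variables, with $\mu$ arbitrarily large, for which at most $\frac{35}{36}\mu+28$ can. We prove a similar bound for the zeros of finite map germs $(\RR^3,0)\to(\RR^3,0)$. Hence three is the least dimension in which a real fat point can be a limit of distinct complex points without being a limit of distinct real points. Moreover, an open set of ternary forms of degree $11$ has no morsification whose critical points are all real.
\end{abstract}

\maketitle

\section{Introduction}

Morsifications with only real critical points have been a standard tool since the work of A'Campo \cite{AC} and Gusein-Zade \cite{GZ}, who used them to read the intersection form and the monodromy of a plane curve singularity from a real picture. The method raises the question of whether every real isolated singularity has such a morsification. In this paper we show that, from three variables on, a fixed proportion of the critical points can be forced to stay non-real.

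Call a holomorphic map \emph{real} if it commutes with complex conjugation. Let $\varphi:(\CC^n,0)\to(\CC^n,0)$ be a real germ with an isolated zero of multiplicity $\mu(\varphi)$. We write $\muR(\varphi)$ for the largest $r$ such that $\varphi$ is the uniform limit, on a neighborhood of $0$, of real holomorphic maps having $r$ distinct real zeros that tend to $0$. For a real function $f$ with Milnor number $\mu(f)<\infty$, we define $\muR(f)$ in the same way, using real perturbations of $f$ and their critical points. Thus $\muR\le\mu$, and $\muR(f)=\mu(f)$ exactly when $f$ has a morsification with only real critical points.

Our main result, Theorem~\ref{thm:main}, provides real polynomials $f_N$ and real polynomial maps $\varphi_N$ in three variables with
\[
\begin{aligned}
\mu(f_N)&=72N+1000, &\qquad \muR(f_N)&\le 70N+1000 &\qquad&(N\ge 11),\\
\mu(\varphi_N)&=72N+144, & \muR(\varphi_N)&\le 70N+144 &&(N\ge 1).
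\end{aligned}
\]
The second line does not follow from the first, because a gradient has perturbations that are not gradients.

\medskip

For functions of two variables, the equality $\muR=\mu$ was obtained in \cite{AC,GZ} when all branches of the zero curve are real. Leviant and Shustin \cite{LS} extended it to many curves with conjugate branches and conjectured it in general, and Portilla Cuadrado \cite{PC} recently proved their conjecture. In any number of variables, Vassiliev \cite[\S 6, Problem C]{Va} asked whether every component of the complement of the discriminant in a real versal deformation contains a morsification with $\mu$ real critical points, as is the case for simple singularities. For $f_N$, no component does.

The question for maps also belongs to interpolation theory, where de Boor \cite{dB} asked for the limits of Lagrange projectors. De Boor and Shekhtman \cite{dBS} determined these limits in two variables, over both $\CC$ and $\RR$. In particular, an ideal of $\RR[x,y]$ that is primary to the origin is a limit of ideals of distinct real points, so $\muR(\varphi)=\mu(\varphi)$ for $n=2$. In three variables some ideals are not even limits of complex points \cite{Ia}. Corollary~\ref{cor:ideals} gives a further, purely real, obstruction, which already affects complete intersections. By the results just quoted, the number of variables is optimal in both of our families.

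The obstruction is invisible to the complex topology of the singularity, as the next two examples show.

\begin{example}\label{ex:cheb}
Let $f=x_1^D+\dots+x_n^D$, and let $T$ be the monic Chebyshev polynomial of degree $D$. For $s>0$, the perturbation $s^D\big(T(x_1/s)+\dots+T(x_n/s)\big)$ has $(D-1)^n$ real critical points. Thus $\muR(f)=\mu(f)$.
\end{example}

\begin{example}\label{ex:kummer}
For all small $\tau>0$, the quartic form
\[
(1+\tau)(x_1^4+x_2^4+x_3^4+x_4^4)-x_1^2x_2^2-x_3^2x_4^2+(x_1^2+x_2^2)(x_3^2+x_4^2)
\]
has $\mu=81$ and $\muR<81$. Like every quartic form with an isolated critical point, it has the complex topological type of $x_1^4+\dots+x_4^4$. Theorem~\ref{thm:homog} gives homogeneous examples in three variables.
\end{example}

The proof rescales a perturbation until its lower order terms become visible. Zeros can then be lost along non-real directions at infinity. To avoid this loss, the zero set of the rescaled limit must break into lines and conics with prescribed points at infinity. We arrange that this would put too many prescribed lines on a cubic surface.

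Several ingredients have well-known models. The rescaled limits are deformations of negative weight in the sense of Pinkham \cite{Pi}. The functions $f_N$ are variants of the singularities of Yomdin \cite{Yo}, with different orders at different nodes of the tangent cone. The count of zeros in \S\ref{sub:count} is an elementary form of the slope formula on non-archimedean curves \cite{BPR}.

\medskip

The paper is organized as follows. In Section~\ref{sec:bound} we bound the number of non-real zeros of a perturbation from below. In Section~\ref{sec:rigid} we prove the geometric statements that make this bound positive. Section~\ref{sec:main} contains the main theorem and its consequences for ideals and commuting matrices. Section~\ref{sec:homog} treats homogeneous singularities, and Section~\ref{sec:example} verifies Example~\ref{ex:kummer}.

\section{A general bound for non-real zeros}\label{sec:bound}

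All varieties are taken over $\CC$, and braces denote rings of convergent power series. We use freely that an isolated zero of a map $\CC^n\to\CC^n$ persists under small perturbations, with the same total multiplicity.

\begin{setup}\label{setup:main}
Throughout this section we fix the following data.
\begin{itemize}
\item[--] A map $\varphi\in\RR[x_1,\dots,x_n]^n$ with $\varphi(0)=0$, and integers $d_i\ge0$ such that $\varphi_i$ has no terms of degree less than $d_i$. Let $\varphi_i^\circ$ be the part of $\varphi_i$ of degree $d_i$. It may be zero.
\item[--] The set $B=V(\varphi_1^\circ,\dots,\varphi_n^\circ)\subseteq\PP^{n-1}$. We assume that $B$ is finite and has no real point, and that the Jacobian matrix of $\varphi^\circ$ has rank $n-1$ along $B$.
\item[--] For each $v\in B$, a representing vector, again called $v$, and a variable $u$ ranging over a hyperplane complementary to $v$. The \emph{level} of $v$ is
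\[
\nu(v):=\dim_\CC \CC\{t,u\}\big/\big(t^{-d_i}\varphi_i(t(v+u)) \mid 1\le i\le n\big).
\]
We assume that all levels are finite.
\end{itemize}
\end{setup}

The levels are the local lengths of a subscheme of the blow-up of the origin. So they do not depend on the choices, and $\nu(\bar v)=\nu(v)\ge1$. Their finiteness implies that $0$ is an isolated zero of $\varphi$.

\begin{definition}
An \emph{arc} is a map $\Phi\in\RR\{s\}[x]^n$ with $\Phi(x,0)=\varphi(x)$ and $\Phi(0,s)=0$. Write $\Phi_{ij}$ for the part of $\Phi_i$ of degree $j$ in $x$. The arc is \emph{nontrivial} if $\Phi_{ij}\ne0$ for some $i$ and some $j<d_i$. In that case, after replacing $s$ by a power of $s$, the number
\[
p:=\min_{i,\ j<d_i}\ \frac{\ord_s\Phi_{ij}}{d_i-j}
\]
is a positive integer. We put $\Psi_i(x,s):=s^{-pd_i}\Phi_i(s^px,s)\in\RR\{s\}[x]$, and we call $\psi(x):=\Psi(x,0)$ the \emph{limit} of the arc.
\end{definition}

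By construction $\psi$ is real, and
\begin{equation}\label{eq:limit}
\psi_i=\varphi_i^\circ+(\text{terms of degree}<d_i),\qquad \psi(0)=0,\qquad \psi\neq\varphi^\circ .
\end{equation}
For any $\psi$ satisfying the first of these conditions, let $Z(\psi)\subseteq\PP^n$ be defined by the forms $w^{d_i}\psi_i(x/w)$. It meets the hyperplane at infinity $\{w=0\}$ in $B$. Near a point $v\in B$, some $n-1$ of these forms define a smooth curve transversal to $\{w=0\}$. Hence either $v$ is isolated in $Z(\psi)$, or $Z(\psi)$ coincides with this curve near $v$. In the second case $v$ lies on a unique irreducible component $\Gamma_v$. The \emph{defect} of $v$ is
\[
\delta(v):=\begin{cases}
\nu(v)&\text{if $v$ is isolated in $Z(\psi)$,}\\
\nu(v)-\min\{\nu(v')\mid v'\in\Gamma_v\cap B\}&\text{otherwise.}
\end{cases}
\]
Thus all defects vanish exactly when each $v\in B$ lies on a curve $\Gamma_v$ and $\nu$ is constant on each $\Gamma_v\cap B$.

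\begin{theorem}\label{thm:bound}
Let $\Phi$ be a nontrivial arc, and let $\delta$ be the defect function of its limit. For every neighborhood of $0$ in $\CC^n$ and all small $s>0$, the map $\Phi(\cdot,s)$ has at least $\sum_{v\in B}\delta(v)$ non-real zeros in that neighborhood, counted with multiplicity.
\end{theorem}

We first show that arcs suffice to compute $\muR$. We then attach a multiplicity to each curve $\Gamma_v$, and finally we count zeros.

\subsection{Reduction to arcs}

\begin{lemma}\label{lem:arc}
\begin{enumerate}
\item[(i)] If $r=\muR(\varphi)$, then there is an arc with $r$ distinct zeros $P_1=0,P_2,\dots,P_r\in s\RR\{s\}^n$.
\item[(ii)] If $\varphi=\nabla f$ and $r=\muR(f)$, then there is such an arc of the form $\nabla_xF$ with $F\in\RR\{s\}[x]$.
\item[(iii)] An arc with a zero $0\neq P\in s\RR\{s\}^n$ is nontrivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take real maps converging to $\varphi$, each with distinct real zeros $P_1,\dots,P_r$ that tend to $0$. Fix $e\ge2$ with $re>\deg\varphi$. Divide each map successively by the monic polynomials $\prod_j(x_i-P_{j,i})^e$, for $i=1,\dots,n$. The remainder is a real polynomial map of degree less than $re$ in each variable, and it has the same $1$-jets at the $P_j$. By the Cauchy integral formula for the remainder, these polynomial maps converge to the remainder of $\varphi$ modulo $x_1^{re},\dots,x_n^{re}$, which is $\varphi$.

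Consider the semialgebraic set of tuples consisting of a real polynomial map with this degree bound and $r$ distinct real zeros of it. We have shown that $(\varphi,0,\dots,0)$ lies in its closure. By the curve selection lemma \cite[Proposition 8.1.13]{BCR}, there is a real analytic curve that starts at this point and lies in the set for small $s>0$. Translating $x$ by $P_1(s)$ gives the arc.

(ii) Apply the same argument to the perturbations of $f$ and their critical points.

(iii) Otherwise, divide the equation $\Phi_i(P(s),s)=0$ by $|P(s)|^{d_i}$ and let $s\to0^+$. This gives a real unit vector at which $\varphi^\circ$ vanishes, whereas $B$ has no real point.
\end{proof}

\subsection{The multiplicity of a curve}

\begin{lemma}\label{lem:mult}
Let $\Psi\in\CC\{s\}[x]^n$ and $R=\CC\{s\}[x]/(\Psi_1,\dots,\Psi_n)$. Let $\Gamma\subseteq\CC^n$ be an irreducible curve on which $\Psi(\cdot,0)$ vanishes. Suppose that, for some $y\in\Gamma$, the completed local ring of $R$ at $(y,0)$ is isomorphic to $\CC[[z,s]]/(s^m)$ as a $\CC[[s]]$-algebra. Then $m$ depends only on $\Psi$ and $\Gamma$.
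\end{lemma}

\begin{proof}
Let $\pp\subseteq R$ be the prime ideal of $\Gamma\times\{0\}$, and let $R_y$ be the local ring at $(y,0)$. The ring $R_y/sR_y$ is regular of dimension one, so $sR_y=\pp R_y$. By faithful flatness, an element of $R_y\setminus sR_y$ is not divisible by $s$ in the completion, and so it is a nonzerodivisor. Therefore $R_y$ embeds both in its completion and in $R_\pp$. It follows that $m$ is the least exponent with $s^m=0$ in $R_\pp$.
\end{proof}

\subsection{The proof of the bound}\label{sub:count}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Fix $v\in B$. For $j<d_i$, write $\Phi_{ij}=s^{p(d_i-j)}L_{ij}$ with $L_{ij}\in\RR\{s\}[x]$. With independent variables $t$ and $w$, set
\[
\Theta_i(u,t,w,s):=\sum_{j\ge d_i}t^{\,j-d_i}\,\Phi_{ij}(v+u,s)+\sum_{j<d_i}w^{\,d_i-j}\,L_{ij}(v+u,s).
\]
When $tw=s^p$, we have
\begin{equation}\label{eq:theta}
\Theta_i=t^{-d_i}\,\Phi_i\big(t(v+u),s\big)=w^{d_i}\,\Psi_i\big((v+u)/w,s\big).
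\end{equation}
By Setup~\ref{setup:main} and Euler's identity, the matrix $\partial\Theta/\partial u$ has rank $n-1$ at the origin. Solve $n-1$ of the equations $\Theta_i=0$ as $u=U(t,w,s)$, and substitute into the remaining $\Theta_i$. This gives a function
\[
\theta(t,w,s)=\sum_{a,b,c\ge0}\theta_{abc}\,t^aw^bs^c
\qquad\text{with}\qquad (\Theta_1,\dots,\Theta_n)=(u-U,\ \theta).
\]
The function $\theta(t,0,0)$ has order $\nu:=\nu(v)$.

Choose $\varepsilon>0$ so that this description is valid for $|t|,|w|,|s|\le\varepsilon$, and so that $\theta(t,0,0)\ne0$ for $0<|t|\le\varepsilon$. After shrinking $\varepsilon$, the points $t(v+U)$ lie in the given neighborhood of $0$, and the points $[v+U]\in\PP^{n-1}$ lie in a neighborhood of $v$ without real points. We take these neighborhoods disjoint for distinct $v\in B$.

Substituting $t=s^p/w$ gives the expansion
\[
\theta(s^p/w,w,s)=\sum_{k\ge0}s^k\theta_k(w),\qquad
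\theta_k(w)=\sum_{pa+c=k}\ \sum_{b\ge0}\theta_{abc}\,w^{b-a}.
\]
Each $\theta_k$ is meromorphic, with a pole of order at most $k/p$ at $w=0$. The coefficient of $w^{-\nu}$ in $\theta_{p\nu}$ is $\theta_{\nu00}\neq0$. So the least index $m=m(v)$ with $\theta_m\neq0$ satisfies
\begin{equation}\label{eq:two}
m(v)\le p\,\nu(v)\qquad\text{and}\qquad \ord_0\theta_m\ge -m(v)/p .
\end{equation}

Choose $0<\eta\le\varepsilon$ so that $\theta_m$ has no zero in $0<|w|\le\eta$. For small $s>0$, consider the function $t\mapsto\theta(t,s^p/t,s)$ on the annulus $s^p/\eta\le|t|\le\varepsilon$. On the outer circle it converges to $\theta(t,0,0)$ as $s\to0$, so its winding number there is $\nu$. On the inner circle, after division by $s^m$, it converges to $\theta_m(w)$ in the coordinate $w=s^p/t$. This coordinate reverses the orientation of the circle, so the winding number there is $-\ord_0\theta_m$. The number of zeros in the annulus is therefore
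\begin{equation}\label{eq:count}
\nu(v)+\ord_0\theta_m\ \ge\ \nu(v)-m(v)/p .
\end{equation}
By \eqref{eq:theta}, these give non-real zeros $t(v+U)$ of $\Phi(\cdot,s)$ with the same multiplicities. Different points of $B$ give different zeros.

It remains to show that the right side of \eqref{eq:count} is at least $\delta(v)$. Near $v$, the scheme $Z(\psi)$ is defined by $u=U(0,w,0)$ and $\theta_0(w)=0$. If $v$ is isolated, then $m(v)=0$ and we are done.

Otherwise $m(v)\ge1$. Take the point $y\in\Gamma_v\cap\CC^n$ of this branch with parameter $w_0$, where $0<|w_0|<\eta$. By \eqref{eq:theta}, near $(y,0)$ the components of $\Psi$ generate the ideal
\[
\big(u-U(s^p/w,w,s),\ s^{m(v)}\big).
\]
Lemma~\ref{lem:mult} shows that $m(v)$ depends only on $\Gamma_v$. Hence, for every $v'\in\Gamma_v\cap B$, we obtain $m(v)=m(v')\le p\,\nu(v')$ from \eqref{eq:two}. This gives $\nu(v)-m(v)/p\ge\delta(v)$.
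\end{proof}

\section{A rigidity property of cubic cones}\label{sec:rigid}

We now construct configurations for which the defects cannot all vanish. An \emph{extension} of a nonzero form $a$ is a complex polynomial whose part of highest degree is $a$. For extensions of ternary forms, $V(\cdot)$ denotes the subset of $\PP^3$ defined by their homogenizations. Fix a real ternary cubic form $a_0$ defining a smooth curve $C\subseteq\PP^2$.

\subsection{Lines and conics on cubic surfaces}

We use the classical fact that a cubic surface with isolated singularities is a cone or contains finitely many lines \cite{BW}.

\begin{proposition}\label{prop:cubic}
Let $(q,e)=(4,2)$ or $(q,e)=(1,6)$. There are positive definite real ternary forms $a_1,\dots,a_q$ of degree $e$ with the following properties.
\begin{enumerate}
\item[(i)] The curves defined by $a_0,\dots,a_q$ are smooth and pairwise transversal, and no three of them meet. In particular, their intersection points fall into pairs $\{v,\bar v\}$ of non-real points.
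\item[(ii)] Let $A_j$ be an extension of $a_j$ for $0\le j\le q$. Suppose that, for all $j\geq 1$, each irreducible component of $V(A_0,A_j)$ has its points at infinity in a single conjugate pair. Then $A_0=a_0(x-z)$ for some $z\in\CC^3$, and $V(A_0,A_j)$ is the union of the lines joining $z$ to the points of $V(a_0,a_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be the sum of the space of polynomials of degree at most one and a complement of $\langle\partial_1a_0,\partial_2a_0,\partial_3a_0\rangle$ in the space of quadratic forms. Then $\dim W=7$, and every extension of $a_0$ has a translate in $a_0+W$.

The surface defined by an extension has the smooth plane section $C$, so its singularities are isolated and lie in $\CC^3$. It is a cone exactly when the extension is a translate of $a_0$. The only such member of $a_0+W$ is $a_0$ itself, so every other member defines a surface with finitely many lines. Let $T\subseteq C^8$ be the set of tuples whose entries are all points at infinity of lines on one such surface. Then $T$ is constructible and $\dim T\le7$.

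For $v,v'\in C$, let $v*v'$ be the third point of $C$ on the line through $v$ and $v'$. Let $T'\subseteq(C\times C)^8$ be the set of tuples $(v_i,v_i')_i$ for which some choice of $P_i\in\{v_i,\ v_i*v_i'\}$ gives $(P_1,\dots,P_8)\in\overline T$. Each of the $2^8$ choices defines a surjective morphism $C^{16}\to C^8$. Hence $T'$ is a proper closed subset of $C^{16}$.

Let $Y$ parametrize tuples $(a_1,\dots,a_q)$ of complex forms of degree $e$ together with, for each $j$, an ordered list of $16/q$ distinct points of $C$ at which $a_j$ vanishes. Since $16/q<3e$, the Riemann--Roch theorem shows that such a list imposes independent conditions on forms of degree $e$. So $Y$ is a vector bundle over an open subset of $C^{16}$, and $\dim Y$ equals the dimension of the space of tuples $(a_1,\dots,a_q)$. The part of $Y$ over $T'$ has smaller dimension. Therefore, for a general tuple $(a_1,\dots,a_q)$, no choice of lists lies in $T'$. The transversality conditions in (i) also hold for a general tuple. Positive definite real forms are Zariski dense, so we can choose such forms with both properties.

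To prove (ii), note that $V(A_0,A_j)$ is a curve transversal to the plane at infinity. Under the hypothesis, its components are therefore lines and conics. Select $8/q$ conjugate pairs in each $V(a_0,a_j)$, and call them $\{v_i,\bar v_i\}$ for $1\le i\le8$.

If the component through $v_i$ is a line, then $v_i$ is the point at infinity of a line on $V(A_0)$. If it is a conic, then it also passes through $\bar v_i$, and its plane meets $V(A_0)$ in a residual line whose point at infinity is $v_i*\bar v_i$. Since $(v_i,\bar v_i)_i\notin T'$, the surface $V(A_0)$ must be a cone, that is, $A_0=a_0(x-z)$. Projection from $z$ is constant on every line or conic of this cone, because $C$ has genus one. So all components of $V(A_0,A_j)$ are lines through $z$.
\end{proof}

\subsection{Curves of critical points}

For gradients we must first recover the polynomials $A_j$. In the next lemma the number $n$ of variables is arbitrary, and $Z(\nabla F)$ is formed with all $d_i=D-1$.

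\begin{lemma}\label{lem:node}
Let $f_0$ be a form of degree $D$, and let $v$ be an ordinary node of $V(f_0)\subseteq\PP^{n-1}$. Let $F$ and $G$ be extensions of $f_0$. Suppose that $v$ is not isolated in $Z(\nabla F)$. Suppose also that
\[
w^DG\big((v+u)/w\big)=Q(y)
\]
for a nondegenerate quadratic form $Q$ and local coordinates $(y_1,\dots,y_{n-1},w)$ centered at $v$. If $F-G$ is not constant, then its part of highest degree vanishes at $v$.
\end{lemma}

\begin{proof}
Let $F-G$ have degree $D-k$, where $1\le k<D$. Put
\[
H:=w^DF\big((v+u)/w\big)=Q(y)+w^kR(y,w).
\]
We must show that $R(0,0)=0$. The branch of $Z(\nabla F)$ through $v$ is parametrized by $w$. Along it we have $\partial H/\partial y=0$, so $y=O(w^k)$ and $H=R(0,0)w^k+O(w^{k+1})$. But $F$ is constant along the branch, so there $H$ is a scalar multiple of $w^D$. Since $k<D$, we get $R(0,0)=0$.
\end{proof}

\begin{setup}\label{setup:f0}
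Take $a_1,\dots,a_4$ from Proposition~\ref{prop:cubic} with $(q,e)=(4,2)$.
\begin{itemize}
\item[--] Let $f_0=a_0a_1a_2a_3a_4$, a form of degree $11$. The singular locus $B$ of $V(f_0)$ consists of $48$ non-real nodes, of which $24$ lie on $C$.
\item[--] Define a \emph{label} $\lambda:B\to\{1,2,3\}$ as follows. For each $j\ge1$, the three conjugate pairs in $V(a_0,a_j)$ receive the labels $1,2,3$. The nodes outside $C$ receive the label $1$. Thus $\sum_{v\in B}\lambda(v)=48+24=72$.
\end{itemize}
\end{setup}

\begin{proposition}\label{prop:gradient}
Let $F$ be a real extension of $f_0$ with $\nabla F(0)=0$. Suppose that each $v\in B$ lies on a curve $\Gamma_v\subseteq Z(\nabla F)$, and that $\lambda$ is constant on each $\Gamma_v\cap B$. Then $F-f_0$ is constant.
\end{proposition}

\begin{proof}
We first note that a form $R$ vanishing on $B$ lies in the ideal $(f_0/a_0,\dots,f_0/a_4)$. Indeed, the curves defined by $a_0$ and $f_0/a_0$ meet transversally, so Max Noether's theorem gives $R=r_0\,f_0/a_0+a_0R'$. The form $R'$ vanishes at the nodes of $V(f_0/a_0)$, and the claim follows by induction on the number of factors.

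Choose extensions $A_j$ of $a_j$ such that $F-A_0\cdots A_4$ has the least possible degree. Suppose that this difference is not constant, and let $R$ be its part of highest degree. At a node in $V(a_i,a_j)$, the local equations of $V(A_i)$ and $V(\prod_{l\ne i}A_l)$, together with $w$, form a system of coordinates. So Lemma~\ref{lem:node} applies with $G=A_0\cdots A_4$ and $Q=y_1y_2$. It shows that $R$ vanishes on $B$. Hence $R=\sum_j r_jf_0/a_j$ for forms $r_j$ with $\deg r_j<\deg a_j$. Replacing each $A_j$ by $A_j+r_j$ lowers the degree of the difference, a contradiction. Therefore
\[
F=A_0A_1A_2A_3A_4+c\qquad\text{for some }c\in\CC.
\]

It follows that each component of $V(A_0,A_j)$ is one of the curves $\Gamma_v$. Its points at infinity lie in $V(a_0,a_j)$ and have the same label, so they lie in one conjugate pair. By Proposition~\ref{prop:cubic}, we have $A_0=a_0(x-z)$, and $A_j(x+z)$ vanishes on the six lines $\CC v$ with $v\in V(a_0,a_j)$. These six points are not collinear, so the linear and constant parts of $A_j(x+z)$ are zero. Thus $F=f_0(x-z)+c$.

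The part of $F$ of degree $10$ is $-\sum z_i\partial_if_0$. It is real, and the $\partial_if_0$ are linearly independent, so $z$ is real. Finally, $\nabla f_0(-z)=\nabla F(0)=0$ and $B$ has no real point. Hence $z=0$.
\end{proof}

\section{The main theorem}\label{sec:main}

We can now state and prove our main result.

\begin{theorem}\label{thm:main}
Let $n\ge3$.
\begin{enumerate}
\item[(a)] For every $N\ge11$, there is a real polynomial $f_N$ in $n$ variables, with an isolated critical point at $0$, such that
\[
\mu(f_N)=72N+1000\qquad\text{and}\qquad\muR(f_N)\le\mu(f_N)-2N.
\]
\item[(b)] For every $N\ge1$, there is a real polynomial map $\varphi_N:\CC^n\to\CC^n$, with an isolated zero at $0$, such that
\[
\mu(\varphi_N)=72N+144\qquad\text{and}\qquad\muR(\varphi_N)\le\mu(\varphi_N)-2N.
\]
\end{enumerate}
\end{theorem}

For ideals of finite colength, we write $I_k\to I$ if a fixed vector space complement of $I$ is also a complement of $I_k$ for large $k$, and the projectors onto it along $I_k$ converge pointwise to the projector along $I$. This is convergence in the Hilbert scheme of points.

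\begin{corollary}\label{cor:ideals}
There is an ideal $I\subseteq\RR[x_1,x_2,x_3]$ of colength $216$, primary to the origin and a local complete intersection, with the following properties.
\begin{enumerate}
\item[(i)] Its complexification is a limit of ideals of $216$ distinct points of $\CC^3$, but $I$ is not a limit of ideals of $216$ distinct points of $\RR^3$.
\item[(ii)] The commuting nilpotent matrices of multiplication by $x_1,x_2,x_3$ on $\RR[x]/I$ are a limit of triples that are simultaneously diagonalizable over $\CC$, but not of triples that are simultaneously diagonalizable over $\RR$.
\end{enumerate}
\end{corollary}

It suffices to prove the theorem for $n=3$. For larger $n$, take $f_N+x_4^2+\dots+x_n^2$ and $(\varphi_N,x_4,\dots,x_n)$. This does not change $\mu$. It does not change $\muR$ either, because the implicit function theorem eliminates $x_4,\dots,x_n$ from any small real perturbation.

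\subsection{Functions}\label{sub:functions}

We use Setup~\ref{setup:f0}. Fix a real linear form $\ell$ with no zero on $B$. For a conjugate pair $P\subseteq V(a_j,a_l)$, let $k_P$ be the product of $\ell^3$ and of the equations of the real lines spanned by the other conjugate pairs in $V(a_j,a_l)$. These lines miss $P$, because $V(a_j,a_l)$ lies on a smooth conic. So $k_Pf_0/(a_ja_l)$ is a real form of degree $11$ that vanishes on $B\setminus P$ and nowhere on $P$. Summing over the pairs with label $i$ gives real forms $g_1,g_2,g_3$ of degree $11$ such that
\begin{equation}\label{eq:g}
g_i(v)\neq0\iff\lambda(v)=i\qquad(v\in B).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put
\[
f_N:=f_0+\sum_{i=1}^3g_i^2\,\ell^{\,iN-11}.
\]
The $i$-th summand has degree $11+iN$. We apply Setup~\ref{setup:main} to $\nabla f_N$, with $d_1=d_2=d_3=10$.

To compute the level of $v\in B$, write $f_N(t(v+u))=t^{11}h(t,u)$. The ideal defining $\nu(v)$ is $(\partial_uh,\ 11h+t\partial_th)$. Put $k=\lambda(v)N$. By \eqref{eq:g},
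\[
h=h_1(t,u)+t^kG(u),\qquad h_1\in(u)^2,\qquad G(0)\ne0,
\]
and $h_1(0,u)$ has a nondegenerate Hessian at $u=0$. On the smooth curve $\partial_uh=0$ we therefore have $u=O(t^k)$ and
\[
11h+t\partial_th=(11+k)G(0)\,t^k+O(t^{k+1}).
\]
Thus $\nu(v)=\lambda(v)N$, and the critical point is isolated.

Noether's formula \cite[Theorem 12.4]{Fu} expresses a local intersection number of hypersurfaces as the product of their multiplicities plus the intersection number of their strict transforms along the exceptional divisor. Applied to the three partial derivatives, it gives
\[
\mu(f_N)=10^3+\sum_{v\in B}\nu(v)=1000+72N.
\]

Let $r=\muR(f_N)$. We may assume that $r\ge2$. By Lemma~\ref{lem:arc}, there is a nontrivial arc of gradients with $r$ distinct real zeros. By \eqref{eq:limit}, its limit is $\nabla F$ for a real extension $F$ of $f_0$ with $\nabla F(0)=0$ and $F-f_0$ not constant. Proposition~\ref{prop:gradient} shows that $\delta(v)>0$ for some $v\in B$. All defects are multiples of $N$, and $\delta(\bar v)=\delta(v)$, so their sum is at least $2N$. Theorem~\ref{thm:bound} now gives $r+2N\le\mu(f_N)$.
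\end{proof}

\subsection{Maps and ideals}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take the sextic $a_1$ from Proposition~\ref{prop:cubic} with $(q,e)=(1,6)$. Now $B=V(a_0,a_1)$ consists of nine conjugate pairs $P_0,\dots,P_8$. Let $h_i$ define the real line spanned by $P_i$. The third point of $C$ on this line is real, so $h_i$ has no zero on $B\setminus P_i$. Let $\ell$ be a real linear form with no zero on $B$, and put
\[
\varphi_N:=(a_0,\ a_1,\ g),\qquad g:=\sum_{i=0}^8\ell^{\,iN}\prod_{j\ne i}h_j .
\]
We apply Setup~\ref{setup:main} with $(d_1,d_2,d_3)=(3,6,0)$, so that $\varphi^\circ=(a_0,a_1,0)$. The level of $v\in P_i$ is the order of $g$ on the line $\CC v$, which is $8+iN$. The ideal $(a_0,a_1)$ defines the reduced union of these $18$ lines. Hence
\[
\mu(\varphi_N)=2\sum_{i=0}^8(8+iN)=144+72N.
\]

Let $r=\muR(\varphi_N)$, which we may assume to be at least $2$, and take an arc $\Phi$ as in Lemma~\ref{lem:arc}(i). We first normalize $\Phi_2$. Let $E$ be a graded complement of $a_0\RR[x]_{\le2}$ in $\RR[x]_{\le5}$. The $\RR\{s\}$-linear map
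\[
\RR\{s\}[x]_{\le2}\oplus(\RR\{s\}\otimes E)\longrightarrow\RR\{s\}[x]_{\le5},\qquad (H,K)\longmapsto(H\Phi_1)_{\le5}+K,
\]
is an isomorphism, since it is one modulo $s$. As $(\Phi_2)_{\le5}$ is divisible by $s$, there is an $H$ divisible by $s$ with $(\Phi_2-H\Phi_1)_{\le5}\in\RR\{s\}\otimes E$. Replace $\Phi_2$ by $\Phi_2-H\Phi_1$. The result is an arc with the same zeros, and it is nontrivial by Lemma~\ref{lem:arc}(iii). Its limit is $\psi=(A_0,A_1,0)$, where $A_j$ is a real extension of $a_j$ and $A_1-a_1\in E$.

The set $Z(\psi)=V(A_0,A_1)$ has no isolated points, so all defects are multiples of $N$. Suppose that they all vanish. The nine pairs have distinct levels, so Proposition~\ref{prop:cubic}(ii) applies. Thus $A_0=a_0(x-z)$, and the affine part of $Z(\psi)$ is the union of the lines $z+\CC v$ for $v\in B$. The vertex $z$ is real because $A_0$ is real, and it is the only real point of these lines. Since $\psi(0)=0$, we get $z=0$.

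Each homogeneous part of $A_1-a_1$ now has degree at most $5$ and vanishes at $18$ points of $C$. By B\'ezout's theorem it is divisible by $a_0$. It also lies in $E$, so it is zero. Hence $\psi=\varphi^\circ$, which contradicts \eqref{eq:limit}.

So some conjugate pair has defect at least $N$, and Theorem~\ref{thm:bound} gives $r+2N\le\mu(\varphi_N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ideals}]
Let $\varphi$ be the map just constructed for $N=1$, and let $I$ be the primary component at the origin of the ideal generated by its entries. The germ $\varphi$ is finite and flat of degree $216$, and its general fiber is reduced. The ideals of these fibers and their multiplication matrices prove both assertions over $\CC$.

Suppose that ideals $I_k$ of $216$ real points converge to $I$, and let $\pi_k$ be the corresponding projectors. The multiplication matrices converge to nilpotent matrices, so the points tend to $0$. The real maps $\varphi-\pi_k\varphi$ vanish at these points and converge to $\varphi$. This contradicts $\muR(\varphi)\le214$ and proves (i).

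Finally, let $X_k$ be triples that are simultaneously diagonalizable over $\RR$ and converge to the multiplication matrices of $\RR[x]/I$. Let $\mathbf 1\in\RR[x]/I$ be the class of $1$. For large $k$, the map $h\mapsto h(X_k)\mathbf 1$ is bijective on a fixed complement of $I$. Its kernels on $\RR[x]$ are then ideals of $216$ distinct real points, and they converge to $I$. This contradicts (i).
\end{proof}

\begin{remark}
The constant $35/36$ is not claimed to be optimal. We do not determine the infimum of $\muR/\mu$ in three variables.
\end{remark}

\section{Homogeneous singularities}\label{sec:homog}

The tangent cone of $f_N$ has non-isolated singularities. In this section we show that the inequality $\muR<\mu$ also occurs for cones over smooth plane curves, and that it is then stable under small changes of the curve.

\begin{theorem}\label{thm:homog}
There is a nonempty open set of real ternary forms $f$ of degree $11$ such that $\muR(f)<\mu(f)=1000$.
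\end{theorem}

Fix $n$ and $D\ge3$. Let $\mathcal L$ be the space of real polynomials in $n$ variables whose terms have degrees between $2$ and $D-1$. A real form $f$ of degree $D$ with an isolated critical point is \emph{obstructed} if $f+L$ has a non-real critical point for every nonzero $L\in\mathcal L$. The substitution $L(x)\mapsto\rho^{-D}L(\rho x)$ with $\rho>0$ shows that it is enough to consider $L$ in the unit sphere of $\mathcal L$.

\begin{lemma}\label{lem:obstructed}
The obstructed forms make up an open set, and they satisfy $\muR(f)<\mu(f)$.
\end{lemma}

\begin{proof}
The critical points of $f+L$ are isolated, so a non-real one persists under small perturbations. Openness follows from the compactness of the unit sphere.

Suppose that $\muR(f)=\mu(f)$. Lemma~\ref{lem:arc}, applied with $B=\emptyset$, gives a nontrivial arc of gradients with $\mu(f)$ distinct real zeros. Its limit is $\nabla(f+L)$ with $0\ne L\in\mathcal L$. A non-real zero of this limit persists as a zero $y(s)$ of $\Psi(\cdot,s)$. Then $s^py(s)$ is an additional zero of the arc that tends to $0$, which is impossible.
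\end{proof}

The following analogue of Theorem~\ref{thm:bound} reads the levels from a family of forms.

\begin{proposition}\label{prop:family}
Let $f_\tau\in\RR[\tau][x]$ be homogeneous of degree $D$ in $x$. Suppose that the singular locus $B$ of $V(f_0)$ consists of non-real ordinary nodes, and that
\[
\nu(v):=\dim_\CC\CC\{\tau,u\}/(\nabla f_\tau(v+u))<\infty\qquad\text{for all }v\in B.
\]
Then at least one of the following holds.
\begin{enumerate}
\item[(i)] The form $f_\tau$ is obstructed for all small $\tau>0$.
\item[(ii)] There is a nonzero $L\in\mathcal L$ such that each $v\in B$ lies on a curve $\Gamma_v\subseteq Z(\nabla(f_0+L))$ and $\nu$ is constant on each $\Gamma_v\cap B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since all $\nu(v)$ are finite, $f_\tau$ has an isolated critical point for small $\tau\ne0$. Consider the pairs $(\tau,L)$ with $\tau>0$ and $\|L\|=1$ such that all critical points of $f_\tau+L$ are real. They form a semialgebraic set. If (i) fails, then the closure of this set contains a point $(0,L)$. Curve selection gives an analytic curve $(\tau(s),L(s))$ that starts at this point and lies in the set for small $s>0$. Put $e=\ord\tau(s)$ and $\Psi=\nabla_x(f_{\tau(s)}+L(s))$.

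Fix $v\in B$. As in \S\ref{sub:count}, the functions $w^{D-1}\Psi_i((v+u)/w,s)$ generate an ideal of the form $(u-U(w,s),\ \theta(w,s))$. Here $\theta$ is holomorphic at the origin, and $\theta(0,s)$ has order $e\,\nu(v)$. Write $\theta=s^m\theta_m(w)+O(s^{m+1})$ with $\theta_m\ne0$.

If $\theta_m(0)=0$, then Hurwitz's theorem gives zeros $w$ of $\theta(\cdot,s)$ that tend to $0$ with $s$. They are nonzero, because $\theta(0,s)\neq0$ for small $s>0$. The corresponding critical points $(v+U)/w$ are not real, a contradiction.

Hence $\theta_m(0)\ne0$, and so $m=e\,\nu(v)\ge1$. In particular, $v$ lies on a curve $\Gamma_v$. By Lemma~\ref{lem:mult}, applied at a point of $\Gamma_v\cap\CC^n$ near $v$, the number $m$ depends only on $\Gamma_v$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
With the notation of \S\ref{sub:functions}, put
\[
f_\tau:=f_0+\tau^3g_1+\tau^4g_2+\tau^5g_3 .
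\]
Fix $v\in B$, and let $h(\tau,u)=f_\tau(v+u)$. By Euler's identity, the ideal defining $\nu(v)$ is $(\partial_uh,\ h)$. On the curve $\partial_uh=0$ we have $u=O(\tau^3)$. By \eqref{eq:g}, on this curve
\[
h=g_{\lambda(v)}(v)\,\tau^{\lambda(v)+2}+O(\tau^6).
\]
Thus $\nu(v)=\lambda(v)+2$. Proposition~\ref{prop:gradient} excludes alternative (ii) of Proposition~\ref{prop:family}. So $f_\tau$ is obstructed for small $\tau>0$, and Lemma~\ref{lem:obstructed} completes the proof.
\end{proof}

\section{An example}\label{sec:example}

We conclude by verifying Example~\ref{ex:kummer}. Let $f_\tau$ be the quartic displayed there. Multiplying $x_3$ and $x_4$ by $\sqrt{-1}$ turns $f_0$ into the Kummer quartic
\[
K=\sum_ix_i^4-\sum_{i<j}x_i^2x_j^2,\qquad\text{with}\qquad \partial_iK=2x_i\Big(3x_i^2-\sum_jx_j^2\Big).
\]
Its singular points are the $16$ points with one coordinate $0$ and the other three equal to $\pm1$. At $(1,1,1,0)$ the Hessian matrix is
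\[
\begin{bmatrix}8&-4&-4&0\\-4&8&-4&0\\-4&-4&8&0\\0&0&0&-6\end{bmatrix},
\]
which has rank $3$. By symmetry, all $16$ points are nodes. Each has a nonzero coordinate among $x_1,x_2$ and another among $x_3,x_4$, so the nodes of $V(f_0)$ are not real. Since $\sum x_i^4$ does not vanish at any node, all levels in Proposition~\ref{prop:family} equal $1$.

We next find the forms of degree $1$, $2$ or $3$ that vanish at the nodes of $V(K)$. These forms are preserved by sign changes of the variables, so we may treat each character of $\{\pm1\}^4$ separately.
\begin{itemize}
\item[--] No squarefree monomial of degree at most $3$ vanishes at all the nodes.
\item[--] A form $\sum c_jx_j^2$ vanishes at them only if any three of the $c_j$ add up to zero. This forces all $c_j=0$.
\item[--] A form $x_i\sum c_jx_j^2$ vanishes at them only if $c_i+c_j+c_k=0$ whenever $i,j,k$ are distinct. It is then a multiple of $\partial_iK$.
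\end{itemize}
So the only forms of these degrees that vanish at the nodes of $V(f_0)$ are the linear combinations of the $\partial_if_0$.

Suppose that alternative (ii) of Proposition~\ref{prop:family} holds, and put $F=f_0+L$. By the Morse lemma, Lemma~\ref{lem:node} applies with $G=f_0$. It shows that the cubic part of $F$ is $\sum z_i\partial_if_0$ for some $z$, and $z$ is real because $F$ is. Then $F(x-z)-f_0$ has degree at most $2$, and a second application of the lemma shows that it is constant. Now $\nabla f_0(z)=\nabla F(0)=0$, which forces $z=0$ and $L=0$, a contradiction.

Hence $f_\tau$ is obstructed for all small $\tau>0$, and Lemma~\ref{lem:obstructed} gives $\muR(f_\tau)<81$.

\begin{thebibliography}{99}

\bibitem{AC} N. A'Campo, \emph{Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes I}, Math. Ann. \textbf{213} (1975), 1--32.

\bibitem{BPR} M. Baker, S. Payne, and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, in Tropical and non-Archimedean geometry, Contemp. Math. \textbf{605}, Amer. Math. Soc., 2013.

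\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{dB} C. de Boor, \emph{What are the limits of Lagrange projectors?}, in Constructive theory of functions (Varna, 2005), Sofia, 2006.

\bibitem{dBS} C. de Boor and B. Shekhtman, \emph{On the pointwise limits of bivariate Lagrange projectors}, Linear Algebra Appl. \textbf{429} (2008), 311--325.

\bibitem{BW} J. W. Bruce and C. T. C. Wall, \emph{On the classification of cubic surfaces}, J. London Math. Soc. (2) \textbf{19} (1979), 245--256.

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GZ} S. M. Gusein-Zade, \emph{Dynkin diagrams for singularities of functions of two variables}, Funct. Anal. Appl. \textbf{8} (1974), 295--300.

\bibitem{Ia} A. Iarrobino, \emph{Reducibility of the families of $0$-dimensional schemes on a variety}, Invent. Math. \textbf{15} (1972), 72--77.

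\bibitem{LS} P. Leviant and E. Shustin, \emph{Morsifications of real plane curve singularities}, J. Singul. \textbf{18} (2018); arXiv:1703.05510.

\bibitem{Pi} H. C. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque \textbf{20}, 1974.

\bibitem{PC} P. Portilla Cuadrado, \emph{Real morsifications via the trace map}, preprint (2026), arXiv:2608.07212.

\bibitem{Va} V. A. Vassiliev, \emph{A few problems on monodromy and discriminants}, Arnold Math. J. \textbf{1} (2015); arXiv:1504.01997.

\bibitem{Yo} Y. Yomdin, \emph{Complex surfaces with a one-dimensional set of singularities}, Siberian Math. J. \textbf{15} (1974), 748--762.

\end{thebibliography}

\end{document}
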